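\documentclass[10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathcal M}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}

\title{Soliton Necks Between Large Hyperbolic Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the long-time behaviour of Ricci flow on a closed three-manifold near any torus of the geometric decomposition that lies between hyperbolic pieces. Whatever the initial metric, the rescaled flow converges there, on the universal cover, to an explicit expanding soliton that is neither homogeneous nor gradient. The least area of the torus is $t^{\gamma+o(1)}$, where $\gamma=\pi/\sqrt{2\pi^2+d^2}$ and $d$ is the hyperbolic distance between the shapes of the two cusps. When all the pieces are hyperbolic, this classifies the blow-down limits and gives the exact exponential law relating time to the radius of the almost-hyperbolic balls in the flow.
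\end{abstract}

{\small\tableofcontents}

\section{Introduction}

A smooth family of metrics $g(t)$ on a manifold $\m$ is a Ricci flow if
\begin{equation}
\partial_t g=-2\Ric_{g(t)}.
\end{equation}
By Perelman's pseudolocality theorem \cite{P1}, the curvature at the centre of an almost Euclidean ball of radius $R$ stays under control for a time of order $R^2$. McLeod \cite{McL} found that hyperbolic balls obey a different law. On a surface, the centre of a hyperbolic disc of radius $R$ stays almost hyperbolic, after rescaling, for a time $e^{cR}$. He conjectured the same time scale in higher dimensions.

In dimension three the flow creates large almost-hyperbolic balls by itself. Our subject is these balls, rather than balls prescribed at time zero. We ask how their radius is related to time, and what the flow looks like where they end.

Throughout, $g(t)$, $t\in[0,\infty)$, is a Ricci flow on a closed connected oriented three-manifold $\m$. Let $H$ be the disjoint union of the hyperbolic pieces in the geometric decomposition of $\m$, with its complete metric $h$ of curvature $-\frac12$. Let $H_\eta$ be obtained from $H$ by cutting off the cusps along horospherical tori of area $\eta$. We start from the following known description. For (b) see \cite{Ham,P2} and \cite[Sections 90, 91]{KL}. For (a) and (c) see Corollary 1.2 and Theorem 1.4 (e5), (e6), (e9) in \cite{B1}.

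\begin{theorem}[Hamilton, Perelman, Bamler]\label{known}
\leavevmode
\begin{enumerate}
\item[(a)] There is a constant $C$ with $|\Rm|_{g(t)}\le C/t$.
\item[(b)] For large $t$ there is a smooth family of $\pi_1$-injective embeddings $\psi_t$ into $\m$, defined on sets exhausting $H$, such that $\psi_t^*g(t)/2t\to h$ smoothly and $\sqrt t\,|\partial_t\psi_t|_{g(t)}\to0$ on compact sets.
\item[(c)] Suppose that a component $N_\eta(t)$ of $\m\setminus\psi_t(\operatorname{int}H_\eta)$ is diffeomorphic to $T^2\times[0,1]$, and let $\ep>0$. If $\eta$ is small and then $t$ is large, $\pi_1(N_\eta(t))$ is generated, at any base point, by loops of length at most $\ep\sqrt t$.
\end{enumerate}
\end{theorem}

We call such a component $N_\eta(t)$ a \emph{neck}. Necks correspond to the tori of the decomposition that have a hyperbolic piece, possibly the same one, on both sides. Theorem \ref{known} says that a neck is long and thin at the scale $\sqrt t$, but it gives neither its size nor its shape.

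Lott \cite{L2} proved that if the curvature is $O(1/t)$ and the diameter is $O(\sqrt t)$, then the blow-downs of the universal cover converge to a homogeneous expanding soliton. For earlier and related results see \cite{L1,LS}. He has recently obtained such convergence for every immortal flow on a Euclidean, Nil or Sol manifold \cite{L3}. None of these results applies to a neck, whose presence violates the diameter bound.

Our first main result is that every neck has a definite limit, and that this limit is not homogeneous. The two cusps adjacent to a neck define two conformal classes of inner products on $\pi_1(N_\eta)\otimes\R$, their \emph{shapes}. The space of such classes is the hyperbolic plane of curvature $-1$. Let $d\ge0$ be the distance between the two shapes. By Mostow--Prasad rigidity, $d$ depends only on the topology. Put
\begin{equation}\label{gamma}
\gamma:=\frac{\pi}{\sqrt{2\pi^2+d^2}},\qquad \varphi(s):=\frac d\pi\arctan\sinh(\sqrt2\gamma s),
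\end{equation}
and define a complete metric on $\R^3$ by
\begin{equation}\label{gd}
g_d:=ds^2+\big(\cosh\sqrt2\gamma s\big)^{1/\gamma}\big(e^{\varphi(s)}dx^2+e^{-\varphi(s)}dy^2\big).
\end{equation}

\begin{theorem}[\textbf{Convergence of necks}]\label{main}
Let $N_\eta(t)$ be a neck, with $\eta$ fixed and sufficiently small, and let $d$ and $\gamma$ be as above. Then there are points $x_t\in N_\eta(t)$ for which the following hold as $t\to\infty$.
\begin{enumerate}
\item[(i)] The universal cover $(\widetilde\m,g(t)/2t)$, based at a lift of $x_t$, converges smoothly to $(\R^3,g_d,0)$.
\item[(ii)] The infimum of the $g(t)$-areas of closed surfaces in $N_\eta(t)$ separating its boundary tori is $t^{\gamma+o(1)}$.
\item[(iii)] The $g(t)$-distance in $N_\eta(t)$ from $x_t$ to each boundary torus is $(1-\gamma+o(1))\sqrt t\log t$.
\item[(iv)] For each $\alpha>0$ there is $L$ such that, for large $t$, the sectional curvatures of $g(t)/4t$ are within $\alpha$ of $-1$ at all points of $N_\eta(t)$ whose $g(t)$-distance from $x_t$ exceeds $L\sqrt t$.
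\end{enumerate}
\end{theorem}

\begin{remark}\label{sol}
The metric $g_d$ is an expanding soliton:
\[
\Ric+g_d+\tfrac12\mathcal L_Yg_d=0,\qquad Y=(1-\gamma)\big(\sqrt2\tanh(\sqrt2\gamma s)\,\partial_s-x\partial_x-y\partial_y\big).
\]
Its scalar curvature is $-3+2(1-\gamma)^2\sech^2(\sqrt2\gamma s)$, so it is not homogeneous, and $Y$ cannot be replaced by a gradient. We check this in Section \ref{prelim}. Inhomogeneous expanders with the same symmetry have been constructed before, for example the gradient soliton of Ramos \cite{R}. We know of no result in the literature in which an inhomogeneous metric arises as a blow-down of a closed three-dimensional flow.
\end{remark}

\begin{remark}
There is no symmetry or smallness assumption. A Ricci flow with sufficiently precise surgery is nonsingular after a finite time, and every closed aspherical three-manifold carries an immortal flow \cite[Theorem 1.1, Corollary 1.3]{B1}. The theorem therefore describes the eventual evolution of an arbitrary metric. On the double of the figure-eight knot complement, for instance, $d=0$. The area is then $t^{1/\sqrt2+o(1)}$ and the limit is $ds^2+(\cosh s)^{\sqrt2}(dx^2+dy^2)$. Other gluing maps make $d$ arbitrarily large, and as $d\to\infty$ the metrics $g_d$ converge to Sol.
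\end{remark}

The proof needs quantitative control of the hyperbolic pieces far into their cusps. Our second main result provides it for every hyperbolic piece, whatever is attached to it. Bamler \cite{B2} proved stability when the whole of a cusped manifold is almost hyperbolic. Here, as in pseudolocality, the distant geometry need not be close to hyperbolic.

\begin{theorem}[\textbf{Hyperbolic balls of logarithmic radius}]\label{balls}
There is a universal $c>0$ with the following property. For each $p\in H$ and all large $t$, the sectional curvatures of $g(t)/4t$ are within $t^{-c}$ of $-1$ on the $g(t)/4t$-ball of radius $c\log t$ about $\psi_t(p)$.
\end{theorem}

In the absence of Seifert pieces the two theorems cover all of $\m$.

\begin{corollary}[\textbf{Blow-down limits and the sharp exponential law}]\label{cor}
Suppose that the geometric decomposition of $\m$ has at least one torus and that all its pieces are hyperbolic.
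\begin{enumerate}
\item[(i)] For any $t_i\to\infty$ and any base points, a subsequence of $(\widetilde\m,g(t_i)/2t_i)$ converges smoothly. The limits that occur are exactly hyperbolic space and the solitons $g_d$ belonging to the necks.
\item[(ii)] Let $p\in H$ and $\alpha\in(0,\frac1{20}]$. Let $R(t)$ be the radius of the largest $g(t)/4t$-ball about $\psi_t(p)$ on which the sectional curvatures of $g(t)/4t$ are within $\alpha$ of $-1$. If $\gamma_*$ is the largest exponent of a neck adjacent to the piece containing $p$, then
\[
t=\exp\Big[\Big(\frac2{1-\gamma_*}+o(1)\Big)R(t)\Big].
\]
\end{enumerate}
\end{corollary}

We now outline the argument. Where the cross-sectional tori are small, the flow is described up to a controlled error by their log-area $a$ and their shape $z$, regarded as functions of one variable. The reduced equations are due to Lott \cite{L2}; see also \cite{List,LS}. Our starting point is a family of quantities $S_k$, $k\in\R$, each of which evolves by a sum of squares. They are analogues of Perelman's weighted scalar curvature, which has a similar evolution when the weight solves the heat equation; see Streets \cite{S}. Using all $k$ at once gives a Harnack inequality, in which equality holds on the solitons \eqref{gd}.

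We use this inequality twice. First, it limits the speed at which non-hyperbolic geometry can travel up a cusp. Combined with the standard $L^2$-stability estimate \cite{K,Y}, this proves Theorem \ref{balls}. Second, it makes the integral of $\sqrt{1-|\nabla a|^2/2}$ along a neck almost monotone, which forces every limit at the narrowest point to be one of the solitons. A weighted version of the same integral shows that the shape changes only near that point, and this selects the soliton.

We do not treat tori adjacent to Seifert pieces. Corollary \ref{cor} and Lott's results support the following general statement, in which homogeneity cannot be required.

\begin{conjecture}
Every pointed blow-down limit of the universal cover of an immortal Ricci flow on a closed three-manifold is an expanding soliton.
\end{conjecture}

Section \ref{prelim} contains the reduced equations and the Harnack inequality. Theorem \ref{balls} is proved in Section \ref{cusps}. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{necks}.

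\section{Preliminary Material}\label{prelim}

From now on we use the time $\tau=\frac12\log t\ge0$ and write $g$ for the rescaled metric $g(t)/2t$. Thus
\begin{equation}\label{flow}
\partial_\tau g=-2P,\qquad P:=\Ric+g.
\end{equation}
By Theorem \ref{known}(a) and Shi's estimates, every derivative of the curvature of $g$ is uniformly bounded. We write $\Box=\partial_\tau-\Delta$. Constants $C$ may depend on the flow but not on the point or the time.

\subsection*{Invariant flows}

Consider first a solution of \eqref{flow} on $\R\times\R^2$ that is invariant under translations of $\R^2$. At each time it can be written $ds^2+G(s)$. Let $\nu=\partial_s$ be the unit normal to the orbits, and let a prime denote covariant differentiation along $\nu$. Let $\mathcal T$ be the space of conformal classes of inner products on $\R^2$, with \emph{one half} of its metric of curvature $-1$. Define
\begin{equation}\label{defs}
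a=\tfrac12\log\det G,\quad z=[G]\in\mathcal T,\quad v=a'/\sqrt2,\quad W=z',\quad E=1-v^2-|W|^2.
\end{equation}
The normalisation is such that $v^2+|W|^2=\frac14\tr\big((G^{-1}G')^2\big)$. The Ricci tensor has no mixed terms, and
\[
\Ric(\nu,\nu)=-a''-v^2-|W|^2,\qquad -2\Ric|_{\nu^\perp}=G''+a'G'-G'G^{-1}G'.
\]
On invariant functions $\Delta F=F''+\sqrt2vF'$. Hence
\begin{gather}
\Box a=-2,\qquad \partial_\tau z=W'+\sqrt2vW,\qquad \Box\log|\xi|_G\le-1\quad(0\ne\xi\in\R^2),\label{red}\\
P(\nu,\nu)=E-\sqrt2v',\qquad \tr_{\nu^\perp}P=-\partial_\tau a=2(1-v^2)-\sqrt2v'.\label{P}
\end{gather}
The inequality in \eqref{red} follows from $G'(\xi,\xi)^2\le|G^{-1}G'\xi|_G^2|\xi|_G^2$. The trace-free part of $P|_{\nu^\perp}$ has norm $|W'+\sqrt2vW|$. We also record
\begin{equation}\label{conj}
\dv(e^{-a}\nu)=0,\qquad(\partial_\tau+\Delta-\tr P)e^{-a}=-Ee^{-a}.
\end{equation}

\begin{lemma}[Sum of squares]\label{squares}
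For $k\in\R$ let $S_k:=E-2kv'+k^2(1-v^2)$. On an invariant flow,
\begin{equation}\label{Sk}
(\Box+2)S_k=2(E-kv')^2+2\big(v'-k(1-v^2)\big)^2+2|W'+kvW|^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $D=\partial_\tau-\sqrt2v\nu$, so that $\Box F=DF-F''$. Since $\partial_\tau\nu=(E-\sqrt2v')\nu$, we have $[D,\nu]=E\nu$. Differentiating \eqref{red} gives $\Box v=Ev$ and $\nabla_DW=W''+EW$. It follows that
\begin{equation}\label{v2}
\Box(1-v^2)=2v'^2-2Ev^2,
\end{equation}
and that
\[
\Box E=2v'^2+2|W'|^2-2E(1-E),\qquad \Box v'=2Ev'+vE',\qquad E'=-2vv'-2\langle W,W'\rangle.
\]
Adding the terms,
\[
\tfrac12(\Box+2)S_k=(E-kv')^2+v'^2-2kv'(1-v^2)+|W'|^2+2kv\langle W,W'\rangle+k^2(1-v^2-Ev^2).
\]
Finally $1-v^2-Ev^2=(1-v^2)^2+v^2|W|^2$.
\end{proof}

Suppose that the three squares vanish at some time, that $k>0$ and that $v(0)=0$. Then
\begin{equation}\label{profile}
v=\tanh ks,\qquad |W|=\sqrt{1-k^2}\,\sech ks,\qquad \cosh(ks)\,W\ \text{is parallel}.
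\end{equation}
So $k\le1$, and $z$ runs monotonically along a geodesic segment of $\mathcal T$ of length $\pi\sqrt{1-k^2}/k$. Along a geodesic, $G$ can be diagonalised in a fixed basis. Integrating, we find that the metric is $g_d$, where
\begin{equation}\label{kd}
\frac d{\sqrt2}=\frac{\pi\sqrt{1-k^2}}k,\qquad\text{equivalently}\qquad k=\sqrt2\gamma.
\end{equation}

We can now check Remark \ref{sol}. Write $g_d=ds^2+e^{2f_1}dx^2+e^{2f_2}dy^2$. By \eqref{profile} we have $E=kv'$ and $f_i''+kvf_i'=\gamma$. These are the normal and tangential components of the soliton equation, and \eqref{P} gives the scalar curvature. Suppose $\Ric+g_d+\nabla^2f=0$. On the minimal plane $s=0$ the scalar curvature is critical and $\Ric|_{\nu^\perp}=-\gamma G$. The identity $\nabla\mathrm{Scal}=2\Ric(\nabla f)$ makes $f$ constant on this plane, so $\tr_{\nu^\perp}\nabla^2f=0$ there. This contradicts $\gamma\ne1$.

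\subsection*{Almost invariant regions}

Let $\Gamma\cong\mathbb Z^2$ be the subgroup of $\pi_1(\m)$ belonging to a cusp of $H$, and let $\widehat\m=\widetilde\m/\Gamma$. This manifold is noncompact. For $x\in\widehat\m$, let $\rho(x,\tau)$ be the least number such that the loops at $x$ of at most that length generate $\Gamma$.

\begin{lemma}[Torus charts]\label{charts}
Suppose $\rho(x_i,\tau_i)\to0$. After passing to a subsequence, there are $L_i\to\infty$, lattices $\Lambda_i\subset\R^2$ and embeddings $(-L_i,L_i)\times\R^2/\Lambda_i\to\widehat\m$, sending $0$ to $x_i$ and inducing isomorphisms $\Lambda_i\cong\Gamma$, such that the lifted flows $g(\tau_i+\tau)$, $|\tau|\le1$, converge smoothly on compact sets to a complete invariant flow on $\R^3$.
\end{lemma}

\begin{proof}
A subsequence has a pointed Gromov--Hausdorff limit, which is noncompact and has dimension one or two. We use the standard description of orientable three-manifolds that collapse with bounds on the curvature and its derivatives \cite{CFG,F}. If the limit is two-dimensional, a ball of some fixed radius about $x_i$ lies in a solid torus. If it is a half-line, such a ball lies in a solid torus or in a twisted interval bundle over the Klein bottle. If it is a line, balls of any fixed radius lie in a product of $T^2$ with an interval, on which the metric is arbitrarily $C^j$-close, for each $j$, to one invariant under a free $T^2$-action.

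In the first two cases the neighbourhood has first Betti number one, so its loops cannot generate $\Gamma$. In the third case $\pi_1(T^2)\to\Gamma$ is onto, and hence an isomorphism. Write the invariant metrics as $ds^2+G_i(s)$ with $G_i(0)$ the identity. The Riccati equation and the curvature bounds control the derivatives of $G_i$. The Arzel\`a--Ascoli theorem and \eqref{flow} finish the proof.
\end{proof}

Arguing by contradiction, we obtain $\rho_0>0$ such that each point with $\rho\le\rho_0$ is the centre of a chart of this kind that contains the ball of radius $5$. In this chart the metric and its inverse are uniformly bounded in $C^{20}$ for one unit of time in each direction. The lattice is generated by vectors of length at most $C\rho$. Hence the average $\bar g$ of $g$ over the translations differs from $g$ by $O(\rho)$, and solves \eqref{flow} up to $O(\rho)$. Here and in the next paragraph the estimates include all the derivatives that we shall use.

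In each chart, an element $\xi\in\Gamma\otimes\R$ defines a translation vector field. If $\sigma$ belongs to a reduced basis of the lattice, Taylor's theorem shows that its field differs by $O(|\sigma|^2)$ from $p\mapsto\exp_p^{-1}(\sigma p)$, which does not depend on the chart. The angle of a reduced basis lies between $\pi/3$ and $2\pi/3$. So for every $\xi$, the fields of overlapping charts agree up to a relative error $O(\rho)$. A space-time partition of unity with bounded derivatives now gives vector fields $X_\xi$ on $\{\rho\le\rho_0\}$, linear in $\xi$, which agree with the translation fields of each chart up to a relative error $O(\rho)$.

Fix a basis of $\Gamma$, with fields $X_1,X_2$. Put $G_{ij}=g(X_i,X_j)$, and let $\nu$ be the unit normal for which $(X_1,X_2,\nu)$ is positively oriented. Define $a,z,v,W,E$ and $S_k$ by the same formulas as before. Comparison with $\bar g$ in each chart gives the following facts.
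\begin{itemize}
\item The relations \eqref{red}--\eqref{v2} hold with errors $O(\rho)$. In \eqref{conj} the error is multiplied by $e^{-a}$, and in \eqref{Sk} by $1+k^2$.
\item The derivatives of $a$, $z$ and $\log|X_i|$ of orders one to ten are bounded. The derivatives of these quantities and of $v$ in directions orthogonal to $\nu$ are $O(\rho)$.
\item The tori of a chart have area $(1+O(\rho))e^a$.
\end{itemize}

To absorb the errors we use $r:=|X_1|^\beta+|X_2|^\beta$. By \eqref{red}, if $\beta>0$ and $\rho_0$ are fixed small enough, then on $\{\rho\le\rho_0\}$
\begin{equation}\label{r}
\rho\le Cr,\qquad|\nabla r|+|\partial_\tau r|\le r,\qquad -r\le\Box r\le-\tfrac\beta2r.
\end{equation}

\begin{lemma}[Harnack inequality]\label{harnack}
There is $C_0\ge1$ such that $S_k\ge-C_0(1+k^2)r$ on $\{\rho\le\rho_0\}$ for every $k\in\R$.
\end{lemma}

\begin{proof}
Let $F=S_k+C_0(1+k^2)r$. If $C_0$ is large, independently of $k$, then $(\Box+2)F\ge0$ by \eqref{Sk} and \eqref{r}. We have $|S_k|\le C(1+k^2)$, and $r$ has a positive lower bound both at $\tau=0$ and where $\rho\ge\rho_0/2$. So $F>0$ in these places if $C_0$ is large. The negative part of $F$, extended by zero, is then a bounded subsolution of the heat equation on $\widehat\m$ with zero initial value. It vanishes because $\widehat\m$ is complete with bounded curvature.
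\end{proof}

Define
\[
q:=1-v^2+2C_0r,\qquad\omega:=\sqrt q,\qquad Q:=E+C_0r-v'^2/q.
\]
Fix $r_0>0$ so small that $\rho<\rho_0/2$ and $C_0r\le\frac12$ on the unit ball about any point with $r\le r_0$. The next lemma shows that $q$ measures the failure of $g$ to be hyperbolic.

\begin{lemma}[Estimates for $q$]\label{q}
Where $r\le r_0$ we have
\begin{gather}
q\ge C_0r,\quad Q\ge0,\quad|v'|\le q,\quad|W|\le\omega,\quad|\nabla\log q|\le C,\label{q1}\\
|P|\le Cq^{1/4},\qquad q\le C(|P|+r),\label{q2}\\
\Box\log q\le2(v'/q)^2+Cr/q,\label{q3}\\
(\Box-E)\omega=-Q/\omega+O(\sqrt r).\label{q4}
\end{gather}
\end{lemma}

\begin{proof}
Lemma \ref{harnack} says that $E+C_0r-2kv'+k^2(q-C_0r)\ge0$ for all $k$. Letting $k\to\infty$ gives $q\ge C_0r$, and taking $k=v'/q$ gives $Q\ge0$. Therefore $v'^2/q+|W|^2\le q$. Since $\nabla q=-2vv'\nu+O(r)$, we obtain \eqref{q1}. It holds on the whole unit ball about the point.

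On that ball the values of $q$ are comparable. Interpolating between $|W|\le\sqrt q$ and $|W''|\le C$ gives $|W'|\le Cq^{1/4}$, and the formulas for $P$ give the first part of \eqref{q2}. The second part follows from \eqref{P}, which implies $\tr_{\nu^\perp}P\ge(2-\sqrt2)q-Cr$.

By \eqref{v2} and \eqref{r},
\[
\Box q=2v'^2-2Ev^2+O(r),\qquad|\nabla q|^2=4v^2v'^2+O(rq).
\]
The chain rule now gives
\[
\Box\log q=\frac{2(q+v^2)v'^2}{q^2}-\frac{2v^2Q}q+O(r/q),\qquad
(\Box-E)\omega=\frac{q+v^2}\omega\Big(\frac{v'^2}q-E\Big)+O(r/\omega).
\]
As $q+v^2=1+O(r)$, these imply \eqref{q3} and \eqref{q4}.
\end{proof}

\section{Hyperbolic Propagation Lemmata}\label{cusps}

Fix a cusp of $H$. Let $\Sigma_\eta(\tau)\subset\widehat\m$ be the lift of the image under $\psi_t$ of its horospherical torus of area $\eta$. Suppose that $\eta$ is small and then $\tau$ is large. Horospherical coordinates provide a torus chart near $\Sigma_\eta(\tau)$, so there $a$ is close to $\log\eta$ and $-\nabla a$ points down the cusp. Moreover, by \eqref{q2},
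\begin{equation}\label{start}
r+q\le C\eta^{\beta/2},
\end{equation}
with $C$ independent of $\eta$. For large $\tau$ this bound persists for any prescribed distance down the cusp. The first lemma replaces a prescribed distance by one that is linear in $\tau$.

\begin{lemma}[Long almost-hyperbolic collars]\label{collar}
Let $\ep>0$ be small, let $\eta$ be small depending on $\ep$, and let $\tau$ be large. Then the flow lines of $-\nabla a(\cdot,\tau)$ from $\Sigma_\eta(\tau)$ reach the level $a=-\tau/30$. They sweep out a collar $\Omega(\tau)\cong T^2\times[0,1]$ on which
\[
q\le3\ep,\qquad r\le e^{\beta a/4}.
\]
\end{lemma}

The strategy is to compare $\log q$ with a barrier that is exponential in $a$. Since $a$ is defined only where the tori are small, we must show at the same time that they remain small.

\begin{proof}
We choose in turn $K\ge1/\ep$ large, $r_1\le\min\{r_0,1/(2K)\}$ small, $\eta$ small and $\tau_1$ large. With $\lambda=1/20$, put
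\[
B=\exp\big[-\lambda\big(a-\log\eta+1+\lambda(\tau-\tau_1)\big)\big],\qquad B_*=\log(4/\ep),\qquad D=\partial_\tau-\nabla a.
\]
Then $B<1$ on $\Sigma_\eta(\tau)$ for $\tau\ge\tau_1$. Where $r\le r_1$, we have $Da=\sqrt2v'-2+O(r)\le-\frac12$ by \eqref{P} and \eqref{q1}. Together with \eqref{red} this gives
\begin{equation}\label{B}
D\log B\ge\tfrac1{50},\qquad\Box B=\lambda B\big(2-\lambda-2\lambda v^2+O(r)\big)\ge1.8\lambda B.
\end{equation}

Consider the space-time trajectories of $D$ that start on $\Sigma_\eta(\tau)$ for some $\tau\ge\tau_1$, or at time $\tau_1$ on the part of the cusp between $\Sigma_\eta(\tau_1)$ and the level $B=B_*$. The length of that part is bounded in terms of $\ep$, so \eqref{start} holds at every starting point. Stop each trajectory when $B=B_*$, and let $\mathcal U$ be their union. Since the speed of $\Sigma_\eta(\tau)$ tends to zero, $D$ crosses it transversally into $\mathcal U$. Thus the time slices of $\mathcal U$ are compact, and its parabolic boundary consists of starting points and points with $B=B_*$. This construction is valid on any interval $[\tau_1,T]$ during which $r\le r_1$ on $\mathcal U$.

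\medskip\noindent\underline{Claim:} On such an interval, $Z:=\log(q/\ep)+Kr-B$ is negative on $\mathcal U$.

\smallskip\noindent\underline{Proof of Claim:} At starting points $q\le\ep/2$, and everywhere $q\le2$ and $Kr\le\frac12$. So $Z<0$ on the parabolic boundary. At a first zero of $Z$ we would have $\Box Z\ge0$, $\nabla Z=0$ and $q=\ep e^{B-Kr}\ge\ep/2$. Write $\kappa=v'/q\in[-1,1]$. If $K$ is large, \eqref{q3}, \eqref{r} and \eqref{B} give
\begin{equation}\label{touch}
1.8\lambda B+r\le2\kappa^2.
\end{equation}
In particular $\lambda B\le10/9$. Hence $q\le\ep e^{23}\le\frac12$, and so $v^2\ge\frac12$. The equation $Z'=0$ reads $-2v\kappa+\sqrt2\lambda vB=O(Kr)$. Dividing by $v$, we obtain
\[
2\kappa^2\le1.5(\lambda B)^2+CK^2r^2\le1.7\lambda B+CK^2r^2.
\]
This contradicts \eqref{touch} if $CK^2r_1\le1$, and the claim follows.
\medskip

By the claim, $q\le3\ep$ at the points of $\mathcal U$ where $B\le1$. At such points
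\[
\partial_\tau\log|X_i|=O(|P|+r)=O(\ep^{1/4}).
\]
Also $(\log|X_i|)'=v/\sqrt2+O(|W|)$, so that
\begin{equation}\label{slope}
\langle\nabla a,\nabla\log|X_i|\rangle=1+O(\sqrt\ep),\qquad|\nabla a|^2=2+O(\ep).
\end{equation}
Thus $r$ decreases along a trajectory while $B\le1$. By \eqref{B}, the trajectory then stops within time $50\log B_*$, during which $r$ grows by a factor bounded in terms of $\ep$. Hence $r\le C(\ep)\eta^{\beta/2}\le r_1/2$ on $\mathcal U$ up to time $T$. By continuity, all of this holds for every $T$.

At a fixed time, a flow line of $-\nabla a$ from $\Sigma_\eta(\tau)$ cannot leave $\mathcal U$ while $B\le1$. By \eqref{slope} it reaches the level $B=1$, where $a<-\tau/30$ if $\tau$ is large. Also by \eqref{slope}, $re^{-\beta a/4}$ decreases along the flow line. It is initially at most $1$ by \eqref{start}.
\end{proof}

The far ends of the collars have exponentially small volume. We can therefore cut off there in the usual $L^2$-stability estimate. Fix $\ep$ small enough for the following proof, and take $\eta$ small enough for all the cusps.

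\begin{lemma}[Rate of convergence]\label{rate}
For large $\tau$ we have $|P|\le Ce^{-\tau/400}$ on $\psi_t(H_\eta)$ and on the part of each collar where $a\ge-\tau/80$. There is $\delta\in(0,\beta/2)$ such that
\[
r+q\le Ce^{-\delta\tau}\quad\text{on the torus}\quad T(\tau):=\Omega(\tau)\cap\{a=-\tau/80\}.
\]
Moreover $z|_{T(\tau)}$ converges uniformly to the shape of the cusp.
\end{lemma}

\begin{proof}
Attach all the collars to $\psi_t(H_\eta)$. The resulting manifolds form a space-time immersed in $\m\times\R$, on which \eqref{flow} holds and $|P|\le C\ep^{1/4}$. In dimension three, the curvature tensor differs by $O(|P|)$ from that of constant curvature $-\frac12$. The evolution of the Ricci tensor therefore gives
\[
\Box|P|^2=-2|\nabla P|^2+4R_{ikjl}P_{ij}P_{kl}\le-2|\nabla P|^2+2|P|^2-2(\tr P)^2+C|P|^3.
\]
Let $\chi=1$ on $\psi_t(H_\eta)$ and $\chi=\chi_0(a+\tau/40)$ on the collars, where $\chi_0$ is smooth, vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Put $A=\chi P$. Integrating $|\nabla A|^2\ge\nabla_iA_{jk}\nabla_jA_{ik}$ by parts and discarding $|\dv A|^2$ gives Koiso's inequality \cite{K}:
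\[
\int|\nabla A|^2\ge\int\big(\tfrac32|A|^2-\tfrac12(\tr A)^2-C|P||A|^2\big).
\]
The space and time derivatives of $\chi$ are bounded, and are supported in a set of volume at most $Ce^{-\tau/40}$. Combining these facts,
\[
\frac d{d\tau}\int|A|^2\le-(1-C\ep^{1/4})\int|A|^2+Ce^{-\tau/40},
\]
and so $\int|A|^2\le Ce^{-\tau/40}$.

Let $x$ be a point of the region in the statement, and let $b=|P|(x)$. The unit ball about $x$ has volume at least $C^{-1}e^{-\tau/80}$, and $\chi=1$ on it. Since $|\nabla P|\le C$, we have $|P|\ge b/2$ on a ball of radius $b/C$. Volume comparison gives $b^5e^{-\tau/80}\le Ce^{-\tau/40}$, which is the first assertion.

By \eqref{q2}, we now have $q\le C(e^{-\tau/400}+e^{\beta a/4})$ on the collar down to $T(\tau)$. This gives the second assertion. Integrating $|z'|\le\sqrt q$ along $\nu$, we see that $z$ changes by at most $Ce^{-\beta L/8}+o(1)$ between a fixed level $a=-L$ and $T(\tau)$. On that level, horospherical coordinates show that $z$ is within $O(\rho)+o(1)$ of the shape of the cusp, where $\rho\le Ce^{-\beta L/4}$. Let $\tau\to\infty$ and then $L\to\infty$.
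\end{proof}

\begin{proof}[Proof of Theorem \ref{balls}]
Since $|\nabla a|\le2$ on the collars, for large $\tau$ every path of $g$-length at most $\tau/200$ from $\psi_t(p)$ lifts to the region of Lemma \ref{rate}. There $|P|\le Ct^{-1/800}$. After rescaling, $c=10^{-3}$ suffices.
\end{proof}

\section{Convergence on the Neck}\label{necks}

Let $N=N_\eta$ be a neck, lifted homeomorphically to $\widehat\m$. By Theorem \ref{known}(c) we may assume that $\rho<\rho_0$ on $N$ for large $\tau$. The fields $X_1,X_2$ orient the two boundary tori so that they represent the same class in $H_2(N)$. Hence $\nu$ points into $N$ along one of them and out of $N$ along the other. On the corresponding collars $\Omega_-$ and $\Omega_+$, the function $v$ is close to $-1$ and $+1$ respectively. In particular the collars are disjoint and contained in $N$.

Let $T_\pm(\tau)$ be the tori of Lemma \ref{rate}, and let $I=I(\tau)$ be the part of $N$ between them. By \eqref{r} and the maximum principle,
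\begin{equation}\label{small}
r\le Ce^{-\delta\tau}\ \text{ on }I,\qquad\omega+|\nabla\omega|\le Ce^{-\delta\tau/2}\ \text{ on }\partial I.
\end{equation}
So Lemma \ref{q} applies on all of $I$ for large $\tau$.

We integrate with respect to $d\mu=e^{-a}dV$. In a torus chart this measure projects to $(1+O(\rho))\,ds$. The boundary of $I$ moves with bounded speed and has bounded $e^{-a}$-weighted area. Therefore \eqref{conj} and Green's formula give, for smooth $F$,
\begin{equation}\label{int}
\frac d{d\tau}\int_IF\,d\mu=\int_I\big(\Box F-EF+O(r)F\big)\,d\mu+O\Big(\sup_{\partial I}\big(|F|+|\nabla F|\big)\Big).
\end{equation}

\begin{lemma}[Almost monotonicity]\label{mono}
There is $L_0$ such that, for large $\tau$,
\[
\mu(I)\le C\tau,\qquad\int_I\omega\,d\mu\le L_0,\qquad\text{and}\qquad\int^\infty\!\!\int_I\frac Q\omega\,d\mu\,d\tau<\infty.
\]
\end{lemma}

\begin{proof}
Take $F=1$ in \eqref{int}. Since $E\ge-C_0r$, we get $\frac d{d\tau}\mu(I)\le C+Ce^{-\delta\tau}\mu(I)$, which gives the first bound. Taking $F=\omega$ and using \eqref{q4} and \eqref{small},
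\[
\frac d{d\tau}\int_I\omega\,d\mu\le-\int_I\frac Q\omega\,d\mu+C\tau e^{-\delta\tau/2}.
\]
Integrate in time, recalling that $Q\ge0$.
\end{proof}

Put $U=a+2\tau$. Up to a constant, $U$ is the logarithm of the cross-sectional area in the unscaled flow, and $\Box U=O(r)$. Let $m(\tau)=\min_IU$, attained at a point $x_\tau$. This point is interior, because $a$ decreases into $I$ along $\partial I$. Hence $v(x_\tau)=0$. The points $x_\tau$ will be the points $x_t$ of Theorem \ref{main}.

\begin{lemma}[Limits are solitons]\label{limit}
Every sequence $\tau_i\to\infty$ has a subsequence along which the metrics in torus charts about $x_{\tau_i}$ converge to an invariant metric satisfying \eqref{profile}, for some $k\in[\pi/L_0,1]$.
\end{lemma}

\begin{proof}
Lemma \ref{charts} gives an invariant limit flow on the time interval $[-1,1]$. We have $q(x_{\tau_i})\ge1$, while $q\to0$ on $\partial I$ and $|\nabla\log q|\le C$. So the distance from $x_{\tau_i}$ to $\partial I$ tends to infinity, and every compact subset of the limit space-time comes from within $I$.

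By Lemma \ref{harnack} and \eqref{small}, the limit has $S_k\ge0$ for every $k$. The nonnegative functions $qQ\le CQ/\omega$ converge to $(1-v^2)E-v'^2$, which therefore vanishes identically by Lemma \ref{mono}.

Let $k$ be the value of $v'$ at the base point of the limit. This point is a minimum of $a$, so $v=0$ there and $k\ge0$. Consequently $S_k=E-v'^2=0$ at the base point. By \eqref{Sk} and the strong maximum principle, $S_k$ vanishes on $\R^3\times[-1,0]$, and so do the three squares. In particular $v=\tanh ks$ at time zero. By Lemma \ref{mono}, $\int_\R\sech ks\,ds\le L_0$. Thus $k\ge\pi/L_0$, and \eqref{profile} holds.
\end{proof}

The function $m$ is locally Lipschitz. By \eqref{P} and Lemma \ref{limit}, for almost every large $\tau$,
\begin{equation}\label{speed}
\frac{dm}{d\tau}=\sqrt2\,v'(x_\tau)+o(1)\ge\frac\pi{L_0}.
\end{equation}

So far $k$ might depend on the sequence. There might also be other necks within $I$, or the shape might drift slowly over the long remaining part of $I$. The next lemma excludes these possibilities. The point is that an exponentially weighted integral of $\omega$ grows at a rate quadratic in the exponent, whereas \eqref{speed} supplies a gain that is linear in it.

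\begin{lemma}[Exponential tails]\label{tails}
There is $\theta>0$ such that $\omega\le Ce^{-\theta(U-m)}$ on $I$ for large $\tau$.
\end{lemma}

\begin{proof}
Fix $0<\theta<\min\{\delta/8,\pi/(7L_0)\}$ and let $J=\int_I\omega e^{\theta U}d\mu$. On $I$ we have $a\le0$, so $e^{\theta U}\le e^{\delta\tau/4}$. By \eqref{small} and the bound on $\mu(I)$, integrals of $O(\sqrt r)e^{\theta U}$ are $o(1)$, and so are boundary terms containing $\omega$ or $\nabla\omega$. By \eqref{conj} we may integrate by parts along $\nu$ with errors of this kind.

Since $U'=\sqrt2v$, equation \eqref{q4} gives
\[
(\Box-E)(\omega e^{\theta U})\le\big(-2\sqrt2\theta v\omega'-2\theta^2v^2\omega+O(\sqrt r)\big)e^{\theta U}.
\]
Insert this in \eqref{int} and integrate the first term by parts. Using $v^2\le1+C_0r$, we obtain
\begin{equation}\label{J}
\frac{dJ}{d\tau}\le2\sqrt2\theta\int_I\omega v'e^{\theta U}d\mu+2\theta^2J+o(1).
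\end{equation}

Let $\Theta(v)=\int_0^v\sqrt{(1-y^2)_+}\,dy$. Then $|\Theta|\le\pi/4$ and $\omega v'=(\Theta(v))'+O(\sqrt r)$. For either choice of sign,
\begin{equation}\label{theta}
v\big(\pm\tfrac\pi4-\Theta(v)\big)\le\sqrt{(1-v^2)_+}\le\omega.
\end{equation}
Indeed, for the upper sign the left side is nonpositive unless $0<v<1$, and in that range $\frac\pi4-\Theta(v)\le\sqrt{1-v^2}$. The lower sign is symmetric.

The chart torus through $x_\tau$ is incompressible in $N$, so it cuts $I$ into parts $I_\pm$ adjacent to $T_\pm$. On $I_\pm$ write $(\Theta(v))'=(\Theta(v)\mp\frac\pi4)'$ and integrate by parts. The boundary terms on $T_\pm$ are nonpositive, and those on the central torus are at most $Ce^{\theta m}$. By \eqref{theta},
\[
\int_I\omega v'e^{\theta U}d\mu\le Ce^{\theta m}+\sqrt2\theta J+o(1).
\]
As $m\to\infty$, \eqref{J} becomes $dJ/d\tau\le6\theta^2J+Ce^{\theta m}$. With \eqref{speed} this gives
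\[
\frac d{d\tau}\big(e^{-\theta m}J\big)\le-\theta^2e^{-\theta m}J+C,
\]
so $e^{-\theta m}J$ is bounded. Finally, $\log\omega$ and $U$ have bounded gradients, and unit balls in $I$ have $\mu$-measure bounded below. The integral bound therefore implies the pointwise one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take a subsequence as in Lemma \ref{limit}, with parameter $k$. Follow the integral curve of $\nu$ through $x_{\tau_i}$, with arclength $s$ measured from that point. By Lemma \ref{tails} there is $K_0$ such that $|v|\ge\frac12$ at all points of $I$ with $U-m\ge K_0$. On bounded intervals, $U-m$ converges smoothly to $\frac{\sqrt2}k\log\cosh ks$. So there is $s_0$ such that, for large $i$, we have $U-m>K_0$ and $v>0$ at $s=s_0$.

From there on $U$ increases and $v\ge\frac12$, until the curve leaves $I$. It must leave through $T_+$, since $\nu$ points inwards along $T_-$. In the backward direction it reaches $T_-$ in the same way. Lemma \ref{tails} now gives
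\begin{equation}\label{decay}
|z'|\le\omega\le Ce^{-\theta|s|/2}
\end{equation}
along the whole curve from $T_-$ to $T_+$, uniformly in $i$.

By \eqref{decay}, the distance in $\mathcal T$ between the values of $z$ at the two ends converges to the length $\pi\sqrt{1-k^2}/k$ of the limiting geodesic. By Lemma \ref{rate} these values converge to the two cusp shapes, whose distance in $\mathcal T$ is $d/\sqrt2$. Thus \eqref{kd} holds, so $k=\sqrt2\gamma$ and the limit is $g_d$. The limit does not depend on the subsequence. Since the charts induce isomorphisms onto $\Gamma$, their universal covers embed in $\widetilde\m$. This proves (i).

In each chart centred on the curve, the curve crosses the tori, whose diameters tend to zero. As $I$ is connected, every point of $I$ lies within $o(1)$ of the curve. So (iv) follows on $I$ from \eqref{decay}, \eqref{q1} and \eqref{q2}. On $N\setminus I$ it follows from Lemma \ref{rate}.

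By (i) and \eqref{speed}, $dm/d\tau\to2\gamma$. Hence
\begin{equation}\label{mina}
m=(\gamma+o(1))\log t,\qquad\min_Na=a(x_\tau)=-(1-\gamma+o(1))\log t.
\end{equation}
The chart torus through $x_\tau$ has $g$-area $(1+o(1))e^{a(x_\tau)}$. For a lower bound, consider the field $e^{-a}\nu$. Its flux through a boundary torus of $N$ is close to $1$. By \eqref{conj}, Lemma \ref{collar} and \eqref{small}, the integral of the absolute value of its divergence is at most
\[
C\int_Nr\,d\mu\le C\eta^{\beta/4}+o(1),
\]
with $C$ independent of $\eta$. For small $\eta$, its flux through any separating surface is thus at least $\frac12$. Such a surface has $g$-area at least $\frac12e^{a(x_\tau)}$. Multiplying by $2t$ and using \eqref{mina} proves (ii).

Continue the integral curve through the collars to $\partial N$. Along it $|a'|=\sqrt2|v|$. By \eqref{decay} and Lemma \ref{rate}, $v$ is as close as we wish to $\pm1$ on the respective halves, outside portions of bounded length. Each half therefore has $g$-length $(1+o(1))|a(x_\tau)|/\sqrt2$. No path in $N$ from $x_\tau$ to $\partial N$ is asymptotically shorter. Indeed $|\nabla a|\le\sqrt2+Cr$, with $r=o(1)$ on $I$ and $r\le e^{\beta a/4}$ on the collars. Multiplying by $\sqrt{2t}$ and using \eqref{mina} proves (iii).
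\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The manifold $\m$ is the union of $\psi_t(H_\eta)$ and finitely many necks. After passing to a subsequence, the base points are of one of three kinds. If they stay at bounded rescaled distance from the centre $x_t$ of a neck, the limit is the corresponding $g_d$. If they stay in the image of a compact subset of $H$, the limit is hyperbolic space by Theorem \ref{known}(b). Otherwise they lie in a neck, with $\rho\to0$ and with distance from the centre tending to infinity. Lemma \ref{charts} then gives a complete limit on $\R^3$, which is hyperbolic by Theorem \ref{main}(iv). This proves (i).

At the centre of a neck, the scalar curvature of $g(t)/4t$ tends to $-6+4(1-\gamma)^2$. This exceeds $-6+\frac6{20}$ because $\gamma\le1/\sqrt2$. So the set where the curvature condition in (ii) fails contains every centre. By Theorem \ref{main}(iv), it lies within bounded rescaled distance of the centres. A path from $\psi_t(p)$ to this set must come within bounded distance of the central torus of an adjacent neck. Theorem \ref{main}(iii) therefore gives $R(t)=\frac12(1-\gamma_*+o(1))\log t$, which is (ii).
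\end{proof}

\begin{thebibliography}{99}
\bibitem{B1} R. H. Bamler, \emph{Long-time behavior of 3-dimensional Ricci flow: introduction}, Geom. Topol. 22 (2018), 757--774, and parts A--D in the same issue.
\bibitem{B2} R. H. Bamler, \emph{Stability of hyperbolic manifolds with cusps under Ricci flow}, Adv. Math. 263 (2014); arXiv:1004.2058.
\bibitem{CFG} J. Cheeger, K. Fukaya and M. Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. 5 (1992), 327--372.
\bibitem{F} K. Fukaya, \emph{Hausdorff convergence of Riemannian manifolds and its applications}, Adv. Stud. Pure Math. 18-I (1990), 143--238.
\bibitem{Ham} R. S. Hamilton, \emph{Non-singular solutions of the Ricci flow on three-manifolds}, Comm. Anal. Geom. 7 (1999), 695--729.
\bibitem{KL} B. Kleiner and J. Lott, \emph{Notes on Perelman's papers}, Geom. Topol. 12 (2008), 2587--2855.
\bibitem{K} N. Koiso, \emph{Non-deformability of Einstein metrics}, Osaka J. Math. 15 (1978), 419--433.
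\bibitem{List} B. List, \emph{Evolution of an extended Ricci flow system}, Comm. Anal. Geom. 16 (2008), 1007--1048.
\bibitem{L1} J. Lott, \emph{On the long-time behavior of type-III Ricci flow solutions}, Math. Ann. 339 (2007), 627--666.
\bibitem{L2} J. Lott, \emph{Dimensional reduction and the long-time behavior of Ricci flow}, Comment. Math. Helv. 85 (2010), 485--534.
\bibitem{L3} J. Lott, \emph{Under Ricci flow, a 3-torus goes flat}, arXiv:2608.30027.
\bibitem{LS} J. Lott and N. Sesum, \emph{Ricci flow on three-dimensional manifolds with symmetry}, Comment. Math. Helv. 89 (2014), 1--32.
\bibitem{McL} A. D. McLeod, \emph{Improved pseudolocality on large hyperbolic balls}, arXiv preprint (2018).
\bibitem{P1} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem{P2} G. Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.
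\bibitem{R} D. Ramos, \emph{An asymptotically cusped three dimensional expanding gradient Ricci soliton}, arXiv:1211.4513.
\bibitem{S} J. Streets, \emph{Scalar curvature, entropy, and generalized Ricci flow}, arXiv preprint (2022).
\bibitem{Y} R. Ye, \emph{Ricci flow, Einstein metrics and space forms}, Trans. Amer. Math. Soc. 338 (1993), 871--896.
\end{thebibliography}

\end{document}
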